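\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Nu}{\mathcal{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Conformal blocks compute renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a volume conjecture for quasi-Fuchsian manifolds. Consider the partition function of the $(2,r)$ Virasoro minimal model in genus $g\geq3$, with independent complex structures in its two chiral halves. As $r\to\infty$, its exponential growth rate converges, in $\Lloc$ on the whole of quasi-Fuchsian space, to the renormalized volume. The proof plays the algebraic description of conformal blocks against the topological one. As a consequence, the Schwarzian derivatives of Bers' simultaneous uniformization are limits of logarithmic derivatives of these partition functions.
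\end{abstract}

\maketitle

\section{Introduction}

\subsection{The two descriptions of conformal blocks}

Conformal blocks can be described topologically, as representations of mapping class groups, or algebraically, as bundles with connection on moduli spaces of curves. Godfard showed that both descriptions are defined over number fields \cite{God}. The comparison between them is analytic: one writes an algebraic section in a flat basis. For conformal blocks of geometric origin, the resulting functions are periods. Whether all conformal blocks are geometric is a question we leave open. Our aim is to determine the size of these functions in a basic family of examples.

For $r$ odd, the $(2,r)$ minimal model has central charge $c=1-3(r-2)^2/r$. Its topological description is the $\mathrm{SO}(3)$ Reshetikhin--Turaev theory at $A=e^{i\pi/r}$. Let $\Nu_r$ be the space that this theory attaches to a closed surface $\Sigma$ of genus $g$. It has an invariant Hermitian form $\langle\ ,\ \rangle$, which is indefinite. The algebraic description supplies the class of the vacuum vector. This is a holomorphic section $\Psi_r$ of $\Nu_r\otimes\lambda^{c/2}$ over Teichm\"uller space $\T$, where $\lambda$ is the Hodge line bundle. The partition function
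\[
Z_r(X,Y)=\langle\Psi_r(X),\Psi_r(Y)\rangle
\]
involves both descriptions. It is holomorphic on $\T\times\Tb$, where the bar denotes the conjugate complex structure. We measure it with the Quillen metric on $\lambda$.

\subsection{The volume conjecture for quasi-Fuchsian manifolds}

By Bers' theorem, $\T\times\Tb$ parametrizes quasi-Fuchsian hyperbolic $3$-manifolds. Let $V(X,Y)$ be the renormalized volume of the one with conformal boundary $X\sqcup\overline Y$, normalized to vanish when $X=Y$.

\begin{theorem*}[\ref{main}]
Let $g\geq3$. After multiplying each $\Psi_r$ by a suitable positive constant,
\[
\frac{12\pi}{|c|}\log|Z_r(X,Y)|\longrightarrow V(X,Y)\qquad\text{in }\Lloc(\T\times\Tb)
\]
as $r\to\infty$ through odd integers.
\end{theorem*}

We also prove a chiral version. In the basis attached to a pants decomposition $P$, the vector $\Psi_r(X)$ grows at the rate given by the renormalized volume of the manifold with one end $X$ and the other end pinched along $P$. In both statements first derivatives converge too. Moreover, the zeros of $Z_r$ have density $o(r)$ (Corollary \ref{cor}).

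\begin{remark}
The convergence is in the mean. The corresponding upper bound holds at every point, but we do not prove a lower bound at a prescribed point.
\end{remark}

\subsection{Earlier work}

The volume conjecture is due to Kashaev \cite{Kas}. Its version at the root $e^{i\pi/r}$ is due to Chen and Yang \cite{CY}. That version concerns manifolds of finite volume; see \cite{BDKY} for an infinite family where it holds.

The formula $|Z|\approx e^{-cV/12\pi}$ is the prediction of three-dimensional gravity, see \cite{Kra,CEZ}. Its classical side, which relates renormalized volume to the Liouville action and to the Weil--Petersson metric, is due to Takhtajan and Teo \cite{TT}; see also \cite{KS}. For Liouville theory, where $c\to+\infty$, Lacoin, Rhodes and Vargas obtained the semiclassical limit on the sphere with equal left and right moduli \cite{LRV}. The corresponding modular functor is constructed in \cite{BGKRX}. That the $(2,r)$ models approach hyperbolic geometry as $r\to\infty$ was proposed in \cite{SSS}. The difficulty here is that $Z_r(X,Y)$ is an oscillating sum, exponentially smaller than its terms, and that $X$ and $Y$ may be arbitrarily far apart.

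Several ideas are borrowed. Subharmonicity is used to bound the growth of flat sections from below, as in \cite{EKMZ}. The Appendix uses efficient triangulations as in \cite{FFM}, transfers them between manifolds in the spirit of \cite{FLPS}, and applies the Kempf--Ness theorem to tensor networks as in \cite{Acu}.

\subsection{Outline of the proof}

The topological description gives an upper bound: changing the pants decomposition multiplies norms by at most the exponential of a volume. The algebraic description shows that the growth rate of $\Psi_r$ minus the renormalized volume is plurisubharmonic. Along a random geodesic in a complete curve of moduli space, the first fact prevents this difference from increasing and the second prevents it from decreasing. It is therefore constant. This gives the chiral statement and the upper bound for $Z_r$.

By the maximum principle, if the upper bound for $Z_r$ is strict somewhere, it is strict everywhere. We carry such a deficit towards a maximally degenerate curve, to a depth which grows with $r$. There $Z_r$ is close to a series of theta type, and the deficit contradicts a sharp uncertainty principle.

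\subsection{Organization of the paper}

Section \ref{prelim} collects the facts we use about minimal models, renormalized volume and complete curves. Section \ref{cusp} contains the estimates near a maximally degenerate curve. The main result is proved in Section \ref{proof}. The topological upper bound is proved in Appendix \ref{app}.

\section{Minimal models and renormalized volume}\label{prelim}

Throughout, $g\geq3$ and $d=3g-3$. We put $\hbar=12\pi/|c|$, so that $\hbar\sim4\pi/r$. The letter $C$ denotes constants independent of $r$.

\subsection{The minimal models}

The simple modules of the Virasoro vertex algebra $L(c,0)$ are indexed by colors $s=1,3,\dots,r-2$. Their weights are
\begin{equation}\label{weights}
h_s=\frac{c-1}{24}+\frac{u^2}{2r},\qquad u=s-\frac r2 .
\end{equation}
Its sheaves of coinvariants form a modular functor, with connections twisted by $\lambda^{c/2}$ \cite{BFM,DGT,DW}. The associated category has $\mathrm{SO}(3)$ fusion rules and twists $e^{2\pi ih_s}=A^{s^2-1}$. By \cite{FK}, it is the even Temperley--Lieb category at $A$. The color $s$ corresponds to the Jones--Wenzl projector on $s-1$ strands. A modular functor is determined by its category and its central charge \cite{BK,God}.

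Hence, on $\T$, the sheaf of coinvariants is $\Nu_r\otimes\lambda^{c/2}$, with $\Nu_r$ as in \cite{BHMV}. This identification is equivariant for the mapping class group, up to scalars of modulus one. Conventions may replace $A$ by $\overline A$, which changes nothing below.

A pants decomposition $P$ gives an orthogonal basis $(e_{\mathbf s})$ of $\Nu_r$, indexed by the admissible colorings $\mathbf s$ of its $d$ curves. We scale it so that $\langle e_{\mathbf s},e_{\mathbf s}\rangle=\pm1$, and write $\|\cdot\|_P$ for the norm in which it is orthonormal. Then
\begin{equation}\label{CS}
|Z_r(X,Y)|\leq\|\Psi_r(X)\|_P\|\Psi_r(Y)\|_P,\qquad \|\Psi_r(\gamma X)\|_{\gamma P}=\|\Psi_r(X)\|_P
\end{equation}
for every mapping class $\gamma$.

\subsection{Renormalized volume}

Let $\omega=\sum d\ell\wedge d\theta$ be the Weil--Petersson form, written in length and twist coordinates. The Quillen metric has Chern form $\omega/24\pi^2$ \cite{ZT}. We use the following properties of $V$, from \cite{TT,KS,Sch}, in the normalization of \cite{BBB}.
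\begin{description}
\item[(V1)] $V$ is symmetric, invariant, nonnegative, and zero on the diagonal.
\item[(V2)] Its derivative in $X$ along a Beltrami differential $\mu$ is $\re\int S\mu\,dx\,dy$. Here $S$ is the Schwarzian of the projective structure at infinity, relative to the Fuchsian one.
\item[(V3)] $i\partial\bar\partial V$ is one quarter of the Weil--Petersson form of $\T\times\Tb$.
\item[(V4)] $V$ is $K$-Lipschitz in each variable for the Weil--Petersson distance, for some $K=K(g)$.
\item[(V5)] $V$ differs from the volume of the convex core by at most half the length of the bending lamination.
\end{description}

By (V4), $V$ extends to the Weil--Petersson completion. We regard a pants decomposition $P$ as the point of the completion where all its curves are pinched. By (V3) and the value of $\hbar$, the functions
\[
\alpha_{r,P}=\hbar\log\|\Psi_r\|_P-V(\cdot,P),\qquad w_r=\hbar\log|Z_r|-V
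\]
are plurisubharmonic, on $\T$ and on $\T\times\Tb$ respectively. The function
\[
G(X,P,Y)=V(X,P)+V(P,Y)-V(X,Y)
\]
is pluriharmonic on $\T\times\Tb$. It is $2K$-Lipschitz in $X$ and in $Y$, and it vanishes when $X=P$ or $Y=P$.

\subsection{Changing the pants decomposition}

Put
\[
d_r(P,P')=\hbar\log\sup_{v\neq0}\frac{\|v\|_{P'}}{\|v\|_P}.
\]
The proof of the next statement is deferred to Appendix \ref{app}.

\begin{proposition}\label{upper}
If $P$ and $P'$ share no curve, then $\limsup_r d_r(P,P')\leq V(P,P')$.
\end{proposition}

Passing through a third decomposition shows that $d_r(P,P')$ is bounded in $r$ for any pair.

\subsection{Complete curves}

\begin{definition}
A \emph{complete curve} is a compact Riemann surface $\Gamma\backslash\D$, together with a holomorphic map $f:\D\to\T$ which is equivariant for a surjection of $\Gamma$ onto the level $3$ mapping class group.
\end{definition}

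For $g\geq3$, the boundary of the Satake compactification of the level $3$ moduli space has codimension at least $2$. By the theorems of Bertini and Lefschetz, a general complete intersection curve therefore gives a complete curve. In high degree, it can be made to pass through any given number of general points. So \emph{given finitely many subsets of $\T$ of positive measure, there is a complete curve whose image meets all of them}.

We will use two classical facts on $\D$. The geodesic flow of $\Gamma\backslash\D$ is mixing. And by Littlewood's theorem, a subharmonic function on $\D$ which is bounded above has a limit along almost every ray from any given point, and is at most the essential supremum of these limits.

\section{Expansions near a maximally degenerate curve}\label{cusp}

Fix $P$. Plumb $2g-2$ copies of $\mathbb P^1\setminus\{0,1,\infty\}$, using the local coordinates $z$, $1-z$, $1/z$ and parameters $q_i=e^{2\pi i\tau_i}$. For $\im\tau_i$ large, this gives a point $X_\tau\in\T$. It tends to $P$ when all $\im\tau_i\to\infty$.

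\subsection{The sewing expansion}

By the sewing theorem \cite{DGT,Gui}, there is a generator $e$ of $\lambda$ on a polydisc around $q=0$, independent of $r$, such that
\begin{equation}\label{sewing}
\Psi_r(X_\tau)=\sum_{\mathbf s}A_{\mathbf s}\prod_iq_i^{h_{s_i}}\,F_{\mathbf s}(q)\;e_{\mathbf s}\otimes e^{c/2},\qquad F_{\mathbf s}(0)=1 .
\end{equation}
The $F_{\mathbf s}$ are holomorphic on this polydisc. To obtain the coefficient of $\prod q_i^{n_i}$, place on each pair of pants the three-point block which equals $1$ on highest weight vectors. Then contract along the $i$-th curve over the subspace of level $n_i$.

Up to a factor independent of $\mathbf s$, the number $|A_{\mathbf s}|^2$ is the product over the pairs of pants of the moduli of the structure constants. These are given by the Dotsenko--Fateev formula \cite{DF,FFK}. Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$ and
\[
\Pi(m)=\prod_{k=1}^m|\gamma(2k/r)|,\qquad \Pi'(m)=\prod_{k=1}^m|\gamma(2k/r-1)| .
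\]
With $m=(s_1+s_2+s_3-1)/2$, the formula reads
\begin{equation}\label{DF}
|C_{s_1s_2s_3}|=\Pi'(1)^{1/2}\,\Pi'(m)\prod_{j=1}^3\frac{\Pi(m-s_j)}{\bigl(\Pi(s_j-1)\Pi'(s_j)\bigr)^{1/2}} .
\end{equation}

Write $u_i=s_i-r/2$. Since $s_i$ is odd, it is determined by $|u_i|\in\frac12+\mathbb N$. Let $A_0$ be the coefficient $A_{\mathbf s}$ of the coloring with all $|u_i|=1/2$, and let $h_0$ be the weight of its color. We call $\mathbf s$ \emph{central} if all $|u_i|\leq r/10$.

\begin{lemma}\label{structure}
For central $\mathbf s$, we have $|A_{\mathbf s}|\leq r^Ce^{C|u|^2/r}|A_0|$.
\end{lemma}

\begin{proof}
Increase by one the argument of a factor in the numerator of \eqref{DF}. This multiplies it by $\gamma(x)$, where $x=\frac12+O(|u|/r)$ stays in a compact subset of $(0,1)$. Since $\gamma(\frac12)=1$, the numerator varies by a factor $e^{O(|u|^2/r)}$. For the denominator, passing from $s$ to $s+1$ multiplies $\Pi(s-1)\Pi'(s)$ by
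\[
\left|\frac{\gamma(2(u+1)/r)}{\gamma(-2u/r)}\right|=\frac{|u|}{|u+1|}\,e^{O(|u|/r)} .
\]
The first factor telescopes.
\end{proof}

\begin{lemma}\label{descendants}
There is $\delta>0$ such that, for central $\mathbf s$ and $n\leq\delta r$, the coefficients of $F_{\mathbf s}$ of total degree $n$ have moduli summing to at most $(Cr)^n/n!$.
\end{lemma}

\begin{proof}
Let $[a_m,a_{-m}]=m$ act on Fock space, with its usual inner product. Let $L^0_m$ be the Virasoro generators of central charge $1$ and momentum $0$. Put
\[
L_m=L_m^0+(p-mQ)a_m\quad(m\neq0),\qquad L_0=L^0_0+\tfrac12(p^2-Q^2),
\]
where $p=u/\sqrt r$ and $Q=\pm(r-2)/2\sqrt r$. This is a Virasoro module of central charge $c$ and weight $h_s$. The two signs of $Q$ give modules which are dual under the standard bilinear pairing. The first singular vector of the Verma module has level $\min(s,r-s)\geq2r/5$. Below that level the Verma, Fock and simple modules coincide. So we may compute in Fock spaces, using opposite signs of $Q$ on the two sides of each curve.

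Let $\Phi$ be a three-point block, and let $\phi_n$ be its norm on vectors of total level $n$. For a unit vector $v$ of that level,
\[
nv=\sum a_{-m}a_mv=\sum\frac{L_{-m}-L^0_{-m}}{p+mQ}\,a_mv,\qquad \sum\|a_mv\|^2=n .
\]
The sums run over $m\geq1$ and over the three tensor factors. Note that $|p+mQ|\geq m|Q|/2$.

On level $k$, the commutation relation gives
\[
\|L^0_{-m}x\|^2\leq\|L^0_mx\|^2+(2mk+m^3/12)\|x\|^2 .
\]
Iterating, we get $\|L^0_{-m}\|^2\leq2n^2+nm^2$ as a map into levels at most $n$. By Cauchy--Schwarz, the terms containing $L^0_{-m}$ contribute at most $C\sqrt{n/r}\,\phi_n$ to $\Phi(v)$.

For the other terms, apply the Ward identity of the vector field $(z^{1-m}-z)\partial_z$, which vanishes at the other two marked points. It expresses $\Phi(L_{-m}x)$ through the $\Phi(L_kx)$ with $k\geq0$, where $L_k$ acts on any of the three factors. The coefficients are at most $C^{m+k}$. Also $\|L_k\|\leq C^{k+1}r$ on the levels considered. Hence, when $n/r$ is small enough,
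\[
\phi_n\leq\sqrt{r/n}\,\sum_{l\geq1}C^l\phi_{n-l}.
\]
By induction, $\phi_n^2\leq(Cr)^n/n!$.

The coefficients of degree $n$ are made of at most $C^n$ products of values of three-point blocks on unit vectors. In each product the levels add up to $2n$, so the product is at most $(Cr)^n/\sqrt{(2n)!}$.
\end{proof}

\subsection{The renormalized volume}

Let $\mathbb H$ be the upper half-plane. For $\sigma\in\mathbb H^d$ with large imaginary parts, put
\[
\iota(\sigma)=(X_{\sigma/2},X_{-\bar\sigma/2}),\qquad G(\sigma)=G(X_{\sigma/2},P,X_{-\bar\sigma/2}).
\]
The map $\iota$ is holomorphic into $\T\times\Tb$. The next lemma is an analogue of the Neumann--Zagier formula for Dehn fillings.

\begin{lemma}\label{NZ}
As $H\to\infty$, $H\,G(H\sigma)\to\pi^2\sum_i\im(-1/\sigma_i)$, locally uniformly on $\mathbb H^d$.
\end{lemma}

\begin{proof}
The $i$-th neck of $X_\tau$ is a flat cylinder of circumference $1$ and height $y_i+O(1)$, where $y_i=\im\tau_i$. A variation of $\tau_i$ is represented by a constant Beltrami differential on a band of height $1$ in the middle of the neck. For $\partial/\partial y_i$ it has modulus $1/2$.

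Consider a projective structure with univalent developing map, and its Schwarzian in the flat coordinate. By Nehari's inequality, this Schwarzian is bounded away from the ends of the neck, and is $O(y_i^{-2})$ on the band. So by (V2), the derivative of $G(X_\tau,P,Y)$ in $\tau_i$ is $O(y_i^{-2})$, uniformly in $Y$. Since $G(P,P,Y)=0$, we get $|G|\leq C\sum1/y_i$. The pluriharmonic functions $H\,G(H\sigma)$ thus form a normal family.

Expanding in Fourier series, the Schwarzian on the band is a constant $S_0$ plus $O(e^{-\pi y_i})$. Hence the complex length $L$ of the holonomy around the neck satisfies $L^2=-2S_0+O(e^{-\pi y_i})$. For the structure attached to $(X_\tau,P)$ we have $L=0$. For the Fuchsian structure we have $L\sim\pi/y_i$. So (V2) gives
\[
\partial_{y_i}V(X_\tau,P)\sim-\frac{\pi^2}{4y_i^2},
\]
the sign being fixed by $V\geq0$. Therefore $V(X_\tau,P)\sim\sum\pi^2/4y_i$.

For purely imaginary $\sigma$ we have $G(\sigma)=2V(X_{\sigma/2},P)$, so the lemma holds there. Both sides are pluriharmonic and invariant under $\sigma\mapsto-\bar\sigma$. Such a function is the real part of a holomorphic function which is real for imaginary $\sigma$. It is therefore determined by its values there.
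\end{proof}

\section{Proof that conformal blocks compute renormalized volume}\label{proof}

\subsection{Statement of the main result}

Fix a pants decomposition $P_*$ and a closed ball $B_*\subset\T$. Rescale $\Psi_r$ so that $\max_{B_*}\alpha_{r,P_*}=0$.

\begin{theorem}\label{main}
Let $g\geq3$. As $r\to\infty$ through odd integers:
\begin{enumerate}
\item for every pants decomposition $P$, $\hbar\log\|\Psi_r\|_P\to V(\cdot,P)$ in $\Lloc(\T)$;
\item $\hbar\log|Z_r|\to V$ in $\Lloc(\T\times\Tb)$.
\end{enumerate}
\end{theorem}

When plurisubharmonic functions converge in $\Lloc$, so do their gradients. With (V2) and the Poincar\'e--Lelong formula, this gives the following.

\begin{corollary}\label{cor}
The differential in $X$ of $\hbar\log|Z_r(X,Y)|$ converges in $\Lloc$ to $\mu\mapsto\re\int S\mu\,dx\,dy$, where $S$ is the Schwarzian of the simultaneous uniformization of $X$ and $\overline Y$. In any compact subset of $\T\times\Tb$, the zero divisor of $Z_r$ has volume $o(r)$.
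\end{corollary}

\subsection{Compactness}

\begin{lemma}\label{compact}
For each $P$, the functions $\alpha_{r,P}$ are locally bounded above, uniformly in $r$.
\end{lemma}

\begin{proof}
Since $d_r(P_*,P)$ is bounded, we may take $P=P_*$. Choose a complete curve meeting the interior of $B_*$. Let $\D_1\subset\D$ be a closed disc containing a fundamental domain and a small disc mapped into $B_*$. Let $m_r$ be the maximum of $\alpha_{r,P_*}\circ f$ on $\D_1$.

By \eqref{CS} and the boundedness of each $d_r(P_*,\gamma P_*)$, this subharmonic function is at most $m_r+C$ on a larger disc. It is nonpositive on the small disc. The two constants theorem gives $m_r\leq(1-\theta)(m_r+C)$ whenever $m_r\geq0$, with $\theta>0$ independent of $r$. So $m_r$ is bounded above.

The bound is uniform under small deformations of the curve. It therefore holds near every point outside a proper analytic subset of $\T$. The maximum principle extends it across that subset.
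\end{proof}

By \eqref{CS}, the $w_r$ are locally bounded above too. So any subsequence has a further subsequence along which each $\alpha_{r,P}$ converges in $\Lloc$ to a plurisubharmonic function $\alpha_P$, and $w_r$ converges to a plurisubharmonic function $w$. Here $w\equiv-\infty$ is allowed a priori. The normalization excludes this for $\alpha_P$. It suffices to show that $\alpha_P=0$ and $w=0$.

\subsection{Proof of the main result}

\textbf{Step 1:} The functions $\alpha_P$ vanish.

We have $\alpha_{\gamma P}(\gamma X)=\alpha_P(X)$. If $P$ and $P'$ share no curve, Proposition \ref{upper} gives
\begin{equation}\label{ineq}
\alpha_{P'}(X)\leq\alpha_P(X)+G(X,P,P').
\end{equation}
Take two pairs $(X_0,P_0)$ and $(X_1,P_1)$, real numbers $b_0>\alpha_{P_0}(X_0)$ and $b_1<\alpha_{P_1}(X_1)$, and $\epsilon>0$. We show that $b_1\leq b_0+C\epsilon$.

Let $U$ be a neighborhood of $X_0$ of diameter less than $\epsilon$, on which $\alpha_{P_0}<b_0$. Choose a complete curve meeting $U$, the set $\{\alpha_{P_1}>b_1\}$, and the $\epsilon$-neighborhoods of $P_0$ and $P_1$. All four sets have positive measure.

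The function $\alpha_{P_1}\circ f$ is bounded above. To see this, fix $d+1$ pants decompositions which pairwise share no curve. For each $\gamma$, one of them, say $P$, shares no curve with $\gamma^{-1}P_1$. Then \eqref{ineq} gives
\[
\alpha_{P_1}(\gamma X)\leq\alpha_P(X)+2K\operatorname{dist}(X,P),
\]
and $f(\D)$ is covered by translates of a compact set.

For a unit tangent vector $\xi$ of $\D$, let $\xi(t)$ be the corresponding geodesic. Define two sets of unit vectors, each based in a small disc.
\begin{itemize}
\item $E_1$ consists of vectors with $f(\xi(0))$ within $\epsilon$ of $P_1$, and $\alpha_{P_1}(f(\xi(t)))>b_1$ for all $t\geq T$.
\item $E_0$ consists of vectors with $f(\xi(0))\in U$, and $G(X_0,P_0,f(\xi(-t)))<3K\epsilon$ for all $t\geq T$.
\end{itemize}
For $T$ large, both have positive measure, by Littlewood's theorem. For $E_0$ we use that $G(X_0,P_0,f(\cdot))$ is bounded, harmonic, and at most $2K\epsilon$ at some point.

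By mixing, for large $t$, the vectors of $E_1$ which the flow carries into $\bigcup_\gamma\gamma E_0$ at time $t$ have measure bounded below. The $\gamma$ for which $\gamma P_0$ and $P_1$ share a curve form finitely many cosets of subgroups of infinite index. For such a subgroup $\Gamma'$, the space $L^2(\Gamma'\backslash\mathrm{PSL}_2(\mathbb R))$ has no invariant vector. So by the Howe--Moore theorem, the contribution of these $\gamma$ tends to $0$.

We can therefore find $\xi\in E_1$ which is carried into $\gamma E_0$ at a time $t\geq T$, where $\gamma P_0$ and $P_1$ share no curve. Put $X=\gamma^{-1}f(\xi(t))\in U$. By \eqref{ineq},
\[
b_1<\alpha_{P_1}(\gamma X)\leq\alpha_{P_0}(X)+G(X,P_0,\gamma^{-1}P_1)\leq b_0+7K\epsilon .
\]
For the last inequality, replace $X$ by $X_0$ and $\gamma^{-1}P_1$ by $\gamma^{-1}f(\xi(0))$, and use the definition of $E_0$.

Hence all the $\alpha_P$ equal one constant. By the normalization and Hartogs' lemma, this constant is $0$. This proves part (1).

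\medskip
\textbf{Step 2:} We have $w\leq0$.

By \eqref{CS} and Step 1, for every $P$,
\[
w(X,Y)\leq G(X,P,Y)\leq2K\operatorname{dist}(Y,P).
\]
Suppose that $w(X,\cdot)>2K\epsilon$ somewhere. Choose a complete curve meeting this set and the $\epsilon$-neighborhood of some $P$. The subharmonic function $w(X,f(\cdot))$ is bounded above. Almost every ray returns to translates of that neighborhood at arbitrarily late times. So its radial limits are at most $2K\epsilon$, which contradicts Littlewood's theorem.

\medskip
\textbf{Step 3:} Near $P$, the partition function is close to a theta series.

Fix $P$. Let $\widetilde\Psi(\tau)\in\Nu_r$ be the sum \eqref{sewing} divided by $e^{c/2}\prod q_i^{h_0}$. Since $h_0=c/24+O(1)$, part (1) shows that $\hbar\log\|\widetilde\Psi\|_P$ converges in $\Lloc$ to
\[
\beta(\tau)=V(X_\tau,P)+6\pi\Bigl(\log|e|+\tfrac1{12}\sum_i\log|q_i|\Bigr).
\]
By the asymptotics of the Quillen metric \cite{BB}, the bracket is $o(y)$ when all $\im\tau_i\in[y,y+1]$. So the same holds for $\beta$.

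Write $\widetilde\Psi=\widetilde\Psi'+\widetilde\Psi''$, where $\widetilde\Psi'$ keeps the central colorings and the terms of $F_{\mathbf s}$ of degree at most $\delta r$. Put $y=\min\im\tau_i$. For $y\geq C$, Lemmas \ref{structure} and \ref{descendants} and formula \eqref{weights} give
\[
\|\widetilde\Psi'\|_P\leq|A_0|\,r^C\exp(Cre^{-2\pi y}).
\]
Every monomial of $\widetilde\Psi''$ has degree at least a fixed multiple of $r$. By Lemma \ref{compact} and Cauchy's inequalities on a fixed torus, $\|\widetilde\Psi''\|_P\leq e^{Cr-\delta'ry}$ for some $\delta'>0$.

Since $\beta=o(y)$, the term $\widetilde\Psi''$ cannot account for the size of $\widetilde\Psi$ at a large fixed $y$. Hence $|A_0|\geq e^{-Cr}$. It follows that $\|\widetilde\Psi''\|_P\leq|A_0|e^{-\delta'ry/2}$ for $y\geq C$. Consequently
\begin{equation}\label{beta}
\beta\leq\liminf_r\hbar\log|A_0|+Ce^{-2\pi y}.
\end{equation}

Now put
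\[
k_r(\sigma)=|A_0|^{-2}\bigl\langle\widetilde\Psi(\sigma/2),\widetilde\Psi(-\bar\sigma/2)\bigr\rangle,\qquad\varphi_r=\hbar\log|k_r| .
\]
The function $k_r$ is holomorphic. When all $\im\sigma_i\geq h\geq C$, the estimates above give
\begin{gather}
\varphi_r\leq\eta(h):=C\bigl(e^{-\pi h}+r^{-1}\log r\bigr),\label{trivial}\\
\varphi_r\leq w_r\circ\iota-G+Ce^{-\pi h}+o(1).\label{sharp}
\end{gather}
The second inequality uses \eqref{beta}, and its $o(1)$ is locally uniform as $r\to\infty$. For $h=r^{2/5}$ we also get
\begin{equation}\label{theta}
k_r(\sigma)=\sum_{\mathbf s\text{ central}}\pm\left|\frac{A_{\mathbf s}}{A_0}\right|^2\exp\Bigl(\frac{\pi i}r\sum_i\sigma_i\bigl(u_i^2-\tfrac14\bigr)\Bigr)+O(r^Ce^{-\pi h}).
\end{equation}

\medskip
\textbf{Step 4:} We have $w=0$.

Let $D(h,H)$ be the closed disc with diameter $[ih,iH]$. For a function $\varphi$, put
\[
a(\varphi;h,H)=-(H-h)\sup_{D(h,H)^d}\varphi .
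\]
By \eqref{theta} and Lemma \ref{uncertainty} below,
\begin{equation}\label{final}
\limsup_r\,a(\varphi_r;r^{2/5},r^{4/5})\leq d\pi^2 .
\end{equation}
Indeed, the lower bound in that lemma is $e^{-O(r^{1/5})}$, which is much larger than the error in \eqref{theta}.

Suppose that $w\not\equiv0$. By Step 2 and the maximum principle, $w<0$ everywhere. Apply Lemma \ref{discs}(1) to $w\circ\iota$, with $\eta=0$. We find $b>0$ and $h_*$ such that $w\circ\iota\leq-b/H$ on $D(h_*,H)^d$ for all large $H$.

Fix a small $\epsilon>0$. On $D(\epsilon H,H)$ we have $\im(-1/\sigma)\geq1/H$. So \eqref{sharp}, Lemma \ref{NZ} and Hartogs' lemma show that, for every large $H$,
\[
\liminf_r\,a(\varphi_r;\epsilon H,H)\geq d\pi^2+b/2 .
\]

Put $h_1=\epsilon H$ and $h_{n+1}=\min(h_n^2,r^{2/5})$, stopping when $r^{2/5}$ is reached. At the $n$-th stage, enlarge the current disc to $D(h_n,h_{n+1}^2)$, then shrink it to $D(h_{n+1},h_{n+1}^2)$. By Lemma \ref{discs} and \eqref{trivial}, the first move decreases $a$ by at most $h_{n+1}^2\eta(h_n)$. The second multiplies it by at least $1-1/h_{n+1}$. We have
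\[
\sum_nh_{n+1}^2\eta(h_n)\leq C\sum_nh_n^4e^{-\pi h_n}+O(r^{-1/5}\log r),\qquad\sum_n\frac1{h_{n+1}}\leq\frac C{h_1^2}.
\]
Both sums are as small as we wish when $H$, and then $r$, are large. This contradicts \eqref{final}, and completes the proof of Theorem \ref{main}. \qed

\begin{lemma}\label{discs}
Let $\varphi$ be plurisubharmonic and at most $\eta$ on $\{\im\sigma_i\geq h\}$, where $\eta\geq0$.
\begin{enumerate}
\item If $h<H\leq H'$, then $a(\varphi;h,H')\geq a(\varphi;h,H)-H'\eta$.
\item If $h\leq h'<H$ and $a(\varphi;h,H)\geq0$, then $a(\varphi;h',H)\geq(1-h'/H)\,a(\varphi;h,H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $\zeta=-1/(\sigma-ih)$, the disc $D(h,H)$ becomes the half-plane $\im\zeta\geq1/(H-h)$. By the three lines theorem, the supremum $M(y)$ of $\varphi$ on $\{\im\zeta_i\geq y\}$ is convex in $y$. Thus $M(y')\leq(y'/y)M(y)+\eta$ for $y'\leq y$, which is (1). Part (2) follows from $D(h',H)\subset D(h,H)$.
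\end{proof}

\begin{lemma}\label{uncertainty}
Let
\[
k(\sigma)=\sum_ub_u\exp\Bigl(\frac{\pi i}r\sum_i\sigma_i\bigl(u_i^2-\tfrac14\bigr)\Bigr)
\]
be a finite sum over $u\in(\frac12+\mathbb N)^d$, with $|b_{(1/2,\dots,1/2)}|=1$. If $0\leq h$ and $h+3\leq H\leq r$, then
\[
\sup_{D(h,H)^d}|k|\geq r^{-C}\exp\Bigl(-\frac{d\pi r}{4(H-h-2)}\Bigr).
\]
\end{lemma}

\begin{proof}
For $t\in[0,\pi]^d$, put
\[
\Theta(t,\sigma)=\sum_ub_u\prod_i\cos(t_iu_i)\,e^{\pi i\sigma_iu_i^2/r}.
\]
Then $|\Theta(0,\cdot)|\leq|k|$. Let $\sigma_0=i(h+1)$. The functions $\cos(tu)$, for $u\in\frac12+\mathbb N$, are orthogonal on $[0,\pi]$. So $|\Theta(t,\sigma_0,\dots,\sigma_0)|\geq1/C$ for some $t$.

In one variable, expanding the cosine and applying Cauchy's formula gives
\[
\Theta(t,\sigma_0)=\frac1{2\pi i}\oint_{\partial D(h,H)}\Theta(0,\sigma)\,M\Bigl(\frac{irt^2}{4\pi(\sigma-\sigma_0)}\Bigr)\frac{d\sigma}{\sigma-\sigma_0},
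\]
where
\[
M(z)=\sum_n\frac{n!\,(4z)^n}{(2n)!}=1+2z\int_0^1e^{z(1-x^2)}dx .
\]
In particular $|M(z)|\leq(1+2|z|)e^{\max(0,\re z)}$. On the contour,
\[
|\sigma-\sigma_0|^2=(H-h-2)(\im\sigma-h)+1 .
\]
Hence $|\sigma-\sigma_0|\geq1$ and $\re\frac i{\sigma-\sigma_0}\leq\frac1{H-h-2}$. So the kernel is at most $r^C\exp\frac{\pi r}{4(H-h-2)}$. Applying this in each of the $d$ variables gives the lemma.
\end{proof}

\appendix

\section{Changes of pants decomposition and hyperbolic volume}\label{app}

This Appendix proves Proposition \ref{upper}. We first bound the state sum of certain layered triangulations sharply. We then show that a bound on covers gives a bound on the base. Finally, we construct covers which are almost entirely layered in this way. We write $v_3$ for the volume of the regular ideal tetrahedron.

\subsection{State sums}

Let $W$ be a compact oriented $3$-manifold and $\Delta\subset\partial W$ a trivalent graph. Consider the Reshetikhin--Turaev invariant of $\Delta$ in the double of $W$. Let $\TV_r(W,\Delta)$ be its largest modulus over all colorings of $\Delta$, and put
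\[
\mathrm L(W,\Delta)=\limsup_r\frac{2\pi}r\log\TV_r(W,\Delta).
\]

Triangulations need not be simplicial. Take one with $N$ tetrahedra, such that $\Delta$ lies in the dual graph of its boundary. Then the invariant is the Turaev--Viro state sum, up to a factor $r^{O(N)}$ \cite{Rob,Tur}. The sum has $r^{O(N)}$ terms. Its edge and vertex weights lie between $r^{-C}$ and $r^C$ in modulus, and its $6j$-symbols are at most $e^{Cr}$ \cite{BDKY}.

\subsection{Stacks}

\begin{definition}
Take a compact oriented surface with $t$ triangles. Label its vertices by $1,2,3,4$, so that adjacent vertices have different labels. Perform $m$ flips of interior edges, each in a quadrilateral carrying all four labels, and attach a tetrahedron for each flip. Call an edge \emph{inner} if it is created and later removed. A \emph{stack} of size $(m,t)$ in a triangulation is a copy of this pile, made of distinct tetrahedra, which contains all tetrahedra around its inner edges.
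\end{definition}

\begin{proposition}\label{stack}
Suppose that a triangulation of $(W,\Delta)$ consists of a stack of size $(m,t)$ and $t'$ other tetrahedra. Then, with $C$ absolute,
\[
\log\TV_r(W,\Delta)\leq\frac{r}{2\pi}v_3m+Cr(t+t')+Cm\log r .
\]
\end{proposition}

\begin{proof}
Fix the colors of all edges other than the inner ones. It suffices to bound the sum over inner edges of the weights of the stack. Double the surface along its boundary and remove the vertices. This gives a punctured surface $S$, which we may assume connected.

Let $b$ and $b'$ be the spin networks dual to the first and last triangulations, with vertices scaled so that theta graphs equal $1$. They lie in the Kauffman skein algebra $\mathcal S$ of $S$. Up to $r^{O(t)}$, our sum is the coefficient of $b'$ in the expansion of $b$. By orthogonality, this is the invariant of $bb'$ in the double of $S\times[0,1]$, again up to $r^{O(t)}$.

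That double is a surgery on the product of the closed surface with a circle. So the invariant is a combination, of total weight $r^{O(t)}$, of the traces of $bb'$ on the spaces $\Nu_r(S)$ with colored punctures. It remains to bound the eigenvalues of $bb'$ on such a space.

\emph{Passing to a quantum torus.} The center of $\mathcal S$ is generated by peripheral loops and by loops threaded with the $r$-th Chebyshev polynomial \cite{FKL1}. On $\Nu_r(S)$ the former act by scalars. The latter act by $-2$, so the classical shadow is the trivial character \cite{BW3}.

Frame the trivial character by sending the four labels to the vertices of a regular ideal tetrahedron. In every triangulation of the stack, the shear coordinates $x_e$ then lie in $\{-1,e^{\pm2\pi i/3}\}$. An edge about to be flipped has $x_e=e^{\pm2\pi i/3}$.

The quantum trace $\Tr$ embeds $\mathcal S$ in the balanced Chekhov--Fock quantum torus \cite{BW1}. By \cite{BW2}, that torus has an irreducible representation $\rho$ in which the generators satisfy $X_e^r=x_e$, and such that $\rho\circ\Tr$ has the same central character as $\Nu_r(S)$. Since $|x_e|=1$, we may take all monomials to be unitary.

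The two algebras have the same PI degree, and the reduced trace of $\mathcal S$ takes values in its center \cite{FKL2}. So the reduced characteristic polynomial of $bb'$, evaluated at this central character, is the characteristic polynomial of $\rho(\Tr bb')$. By Cayley--Hamilton it annihilates $bb'$ on $\Nu_r(S)$. Our eigenvalues are therefore at most $\|\rho(\Tr b)\|\,\|\rho(\Tr b')\|$.

\emph{The cost of a flip.} Since $b'$ has an even number of strands on each edge, $\Tr b'$ is a Laurent polynomial in the $X_e$. Quantum traces are compatible with flips \cite{BW1}. Put $\zeta=A^{-2}$. The flip at $e$ inverts $X_e$, and multiplies the four neighboring generators by $1+\zeta X_e$ or $(1+\zeta X_e^{-1})^{-1}$. The $r$-th powers transform as shear coordinates \cite{BL}.

Thus the new generators are conjugate to unitary operators by $\psi(X_e)$, where $\psi$ is a function on the $r$-th roots of $x_e$ with
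\[
\psi(\zeta^2z)=(1+x_e)^{-1/r}(1+\zeta z)\,\psi(z).
\]
Here $|1+x_e|=1$. So $\log|\psi|$ is a Riemann sum of step $4\pi/r$ for $\log|1+e^{i\theta}|$, whose points stay at distance at least $\pi/3r$ from the singularity. The primitive of this function is periodic, with oscillation $2v_3$. Hence
\[
\frac{\max|\psi|}{\min|\psi|}\leq r^Ce^{rv_3/2\pi}.
\]
At this cost per flip, we may compute the norm of $b'$ in the last triangulation, in a unitary representation.

\emph{A network in its own triangulation.} It remains to show that such a network has norm at most $e^{Crt}$. Products of at most $r-1$ consecutive nonzero factors $|2\sin(2\pi k/r)|$ lie between $e^{-Cr}$ and $e^{Cr}$. So the vertex normalizations are at most $e^{Cr}$, and $n!\leq e^{Cr}|[n]!|$ for $n<r$.

The Jones--Wenzl projector on $n$ strands is a sum of $n!$ permutation braids, with coefficients of modulus $1/|[n]!|$. Substitute this in the state sum for $\Tr$ \cite{BW1}. There are $e^{O(rt)}$ states. Each triangle contributes zero or a unitary monomial. Each edge contributes a matrix entry of a braid with $O(r^2)$ crossings. A crossing has norm at most $1+|1-A^4|=1+O(1/r)$, so this entry is at most $e^{Cr}$.
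\end{proof}

\subsection{Passing to covers}

\begin{lemma}\label{unroll}
Let $F\subset W$ be a properly embedded nonseparating oriented surface, transverse to $\Delta$. Let $W_N$ be a chain of $N$ copies of $W$ cut along $F$. Let $\Delta_N$ consist of the copies of $\Delta$, joined to a suitable fixed graph on each of the two ends. Then $\mathrm L(W,\Delta)\leq\mathrm L(W_N,\Delta_N)/N$.
\end{lemma}

\begin{proof}
Triangulate $W$ with $F$ as a subcomplex, and put the dual graph of $F$ on the ends. The state sum is the trace of a matrix $R$ of size $n\leq r^C$. The entries of $R^N$ are state sums of $(W_N,\Delta_N)$. Finally, $|\operatorname{tr}R|\leq n\,(n\max_{ij}|(R^N)_{ij}|)^{1/N}$.
\end{proof}

A \emph{network} is a finite graph $\mathcal G$, with dual vector spaces on the two halves of each edge and a tensor at each vertex. Let $Z(\mathcal G)$ be its contraction. A finite cover of a network, possibly disconnected, is again a network.

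\begin{lemma}\label{KN}
Let $\mathcal G$ have $E$ edges, with spaces of dimension at most $n$. For any finite cover $\mathcal G_1$,
\[
|Z(\mathcal G)|\leq n^E\sup_{\mathcal G_2}|Z(\mathcal G_2)|^{1/\deg(\mathcal G_2/\mathcal G)},
\]
where $\mathcal G_2$ runs over the finite covers of $\mathcal G_1$.
\end{lemma}

\begin{proof}
Choose inner products. Let $v$ be the tensor product of the vertex tensors. Let $\mu(\mathcal G)$ be the infimum of the norm on the orbit of $v$ under the product of the general linear groups of the edges. Since $Z$ is invariant, $|Z(\mathcal G)|\leq n^{E/2}\mu(\mathcal G)$. We may assume $\mu(\mathcal G)>0$.

The infimum is attained at a pure tensor in the orbit closure. By the Kempf--Ness theorem, a pure tensor is minimal exactly when, on each edge, the normalized reduced density matrices of the two ends agree. This condition lifts to covers. Hence $\mu(\mathcal G_1)=\mu(\mathcal G)^{\deg(\mathcal G_1/\mathcal G)}$.

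Let $v_1$ be the tensor of $\mathcal G_1$, and let $E_1$ be its number of edges. By \cite{FW},
\[
\mu(\mathcal G_1)=\limsup_k\|\mathrm{pr}(v_1^{\otimes k})\|^{1/k},
\]
where $\mathrm{pr}$ is the orthogonal projection on invariants. On an edge of dimension $n'$, the invariants are spanned by the permutations $\varpi\in S_k$. The nonzero eigenvalues of $\frac1{k!}\sum|\varpi\rangle\langle\varpi|$ are the ratios of the dimensions of Schur--Weyl dual representations of $\mathrm{GL}_{n'}$ and $S_k$. They are at least $n^{-k}$.

A permutation on each edge defines a cover $\mathcal G_2$ of degree $k$, and its pairing with $v_1^{\otimes k}$ is $Z(\mathcal G_2)$. Thus $\|\mathrm{pr}(v_1^{\otimes k})\|\leq n^{kE_1/2}\max|Z(\mathcal G_2)|$, and the lemma follows.
\end{proof}

\subsection{Efficient covers}

\begin{lemma}\label{model}
For every $\epsilon>0$, there is a closed hyperbolic $3$-manifold $Q$, triangulated by a stack of size $(m,t)$ and $3t$ other tetrahedra, with $t\leq\epsilon m$ and $v_3m\leq(1+\epsilon)\Vol Q$.
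\end{lemma}

\begin{proof}
The figure-eight knot complement fibers with fiber a punctured torus. Its layered triangulation consists of two regular ideal tetrahedra. Take a characteristic cover of the fiber which factors through the mod $2$ homology cover and has large degree at each puncture. Label its punctures by their images in $(\mathbb Z/2)^2$. Every flip then carries four labels.

A large power of the monodromy lifts and preserves the labels. Its mapping torus has volume $v_3m$, and $t/m$ is small. Fill the cusps along the boundary of the fiber. These slopes are long, so by \cite{FKP} the result $Q$ is hyperbolic, with volume ratio close to $1$. To triangulate $Q$, close up the stack with one layer of prisms.
\end{proof}

We call this triangulation of $Q$ \emph{coarse}. Fix also a \emph{fine} triangulation by small geodesic simplices. After subdividing, we may assume that it refines the coarse one under a PL homeomorphism.

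\begin{lemma}\label{transfer}
Let $W$ be a compact polyhedral handlebody in an oriented hyperbolic $3$-manifold with the same fundamental group. Then $W$ has a finite cover $\widehat W$, a neighborhood of which has a geodesic triangulation immersing simplicially in the fine triangulation of $Q$. Each simplex can be made arbitrarily close to isometric to its image, and the injectivity radius along $\widehat W$ can be made arbitrarily large.
\end{lemma}

\begin{proof}
A point of the compact space $\Omega=\mathrm{PSL}_2(\mathbb C)/\pi_1Q$ is a triangulation of $\mathbb H^3$ with simplices labeled by those of $Q$. The free group $\pi_1W$ acts on $\Omega$, preserving Haar measure.

Partition $\Omega$ into a finite set $I$ of small cells of equal measure, and pick a point $x_i$ in each. By Hall's marriage theorem, each free generator $\gamma$ admits a permutation of $I$ such that $x_{\gamma i}$ is close to $\gamma x_i$ for all $i$. This defines an action of $\pi_1W$ on $I$. The approximation is as good as we wish on any finite subset of the group. Multiplying $I$ by a finite quotient of $\pi_1W$ preserves this and makes the injectivity radius large.

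Let $\widehat W$ be the cover with sheets $I$. Use $x_i$ to triangulate a large neighborhood of the $i$-th copy of a fundamental domain. On overlaps, these triangulations differ by label-preserving isometries close to the identity. So their vertices fall into small clusters. Choose one point in each cluster and straighten the simplices. A small enough perturbation of the vertices of a geodesic triangulation is again a geodesic triangulation.
\end{proof}

\begin{proposition}\label{drilled}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ with the following property. Let $M$ be a closed fibered hyperbolic $3$-manifold. Let $\cL\subset M$ be a geodesic link, disjoint from a fiber, of total length $\ell\leq1/C_\epsilon$. Then, with $C$ absolute,
\[
\mathrm L(M\setminus\cL,\emptyset)\leq(1+C\epsilon)\Vol M+C_\epsilon\ell .
\]
\end{proposition}

\begin{proof}
Take $Q$ from Lemma \ref{model}. Apply Lemma \ref{unroll} twice. First unroll $n$ times along a polyhedral fiber. Then unroll $N$ times along a polyhedral vertical annulus over a nonseparating curve. We obtain a handlebody $W$ of volume $nN\Vol M$ in a cover of $M$. It contains lifts of $\cL$ of total length $nN\ell$, still written $\cL$, and carries a boundary graph $\Delta$. We have
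\[
\mathrm L(M\setminus\cL,\emptyset)\leq\mathrm L(W\setminus\cL,\Delta)/nN .
\]
On the top and bottom of $W$, both $\partial W$ and $\Delta$ are pulled back from the fixed fiber. The two remaining sides do not depend on $N$.

Take $\widehat W$ from Lemma \ref{transfer}, and let $k$ be its degree. Fix $R$, depending only on $Q$, much larger than the number of coarse tetrahedra of $Q$ times the diameter of their lifts to $\mathbb H^3$. Call a fine simplex \emph{bad} if it lies within $3R$ of $\partial\widehat W\cup\cL$. The closed components of $\cL$ in $\widehat W$ have length at least $1$, and its arcs end on the sides. So the number of bad simplices is at most
\begin{equation}\label{bad}
k\,\bigl(C_Q\,nN\ell+C_{Q,M}\,N+C_{Q,M,n}\bigr),
\end{equation}
where subscripts indicate what the constants depend on.

We now triangulate $(\widehat W\setminus\cL,\Delta)$. Cut the fine simplices which meet $\partial\widehat W\cup\cL$ along the polyhedral boundary, the graph and the link. For $\ell$ small, the Margulis lemma shows that each fine simplex meets at most one strand of $\cL$. Subdivide a bounded number of times near these sets, so as to remove a regular neighborhood of $\cL$ and to put $\Delta$ in the dual graph. Farther away, merge fine simplices back into coarse ones. A coarse simplex with a subdivided face is subdivided by coning.

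The result contains every coarse tetrahedron at distance more than $R$ from $\partial\widehat W\cup\cL$. The number of its other tetrahedra satisfies a bound of the form \eqref{bad}.

Take the tetrahedra at distance more than $2R$ which lie over the stack of $Q$, together with all those beneath them in that stack. They form a stack, of some size $(\hat m,\hat t)$. Let $\hat t'$ be the number of remaining tetrahedra.

Two adjacent simplices of $Q$ have the same number of preimages, up to \eqref{bad}. Comparing volumes, each has at most $(1+\epsilon)\Vol\widehat W/\Vol Q$ preimages, again up to \eqref{bad}. By Lemma \ref{model},
\begin{equation}\label{count}
\frac{v_3\hat m+C(\hat t+\hat t')}{knN}\leq(1+C'\epsilon)\Vol M+C_Q\ell+\frac{C_{Q,M}}n+\frac{C_{Q,M,n}}N .
\end{equation}
This triangulation lifts to every finite cover of $\widehat W$, with all counts multiplied by the degree. So Proposition \ref{stack} bounds the invariants of all these covers, uniformly per sheet.

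Finally, cut $W$ along a system of discs, and triangulate $W\setminus\cL$ compatibly. For each coloring of $\Delta$, the state sum is a network on the dual graph of the discs, with edge spaces of dimension $r^{O(1)}$. Covers of this graph are covers of $W$, and their contractions are the corresponding state sums. By Lemma \ref{KN}, $\mathrm L(W\setminus\cL,\Delta)/nN$ is at most the left side of \eqref{count}. Let $N\to\infty$, and then $n\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}

Place $P$ and $P'$ on two different levels of $\Sigma\times S^1$, and let $E$ be their complement. Since they share no curve, $E$ is hyperbolic, by Thurston's theorem.

We first check that $\Vol E=2V(P,P')$. For large $k$, the orbifold with cone angle $2\pi/k$ along $P\cup P'$ is hyperbolic. It is the double of the convex core of a quasi-Fuchsian manifold bent along $P$ and $P'$. As $k\to\infty$, its volume tends to $\Vol E$ and the bending curves become short. By Sullivan's theorem, they become short in the conformal boundary too. The claim follows from (V5).

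The $1/k$ Dehn fillings of $E$ are mapping tori of products of Dehn twists. For large $k$ they are hyperbolic, of volume less than $\Vol E$, and their cores are geodesics whose length tends to $0$. Apply Proposition \ref{drilled}, letting $k\to\infty$ and then $\epsilon\to0$. We get
\[
\mathrm L(E,\emptyset)\leq2V(P,P').
\]

On the other hand, $\TV_r(E,\emptyset)$ is the sum, over the colorings of the link $P\cup P'$, of the squared moduli of its invariants. Apply the unitary $S$-matrix to each component. This turns colored curves into the projectors on the lines $\mathbb Ce_{\mathbf s}$ and $\mathbb Ce'_{\mathbf s'}$, up to factors $r^{O(1)}$. The product of two such projectors has trace $\pm|\langle e_{\mathbf s},e'_{\mathbf s'}\rangle|^2$. Therefore
\[
\sum_{\mathbf s,\mathbf s'}|\langle e_{\mathbf s},e'_{\mathbf s'}\rangle|^4\leq r^C\,\TV_r(E,\emptyset).
\]
Since $\dim\Nu_r\leq r^d$ and $\hbar\sim4\pi/r$, this gives $\limsup_r d_r(P,P')\leq V(P,P')$. \qed

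\end{document}
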